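\documentclass[reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\jp}[1]{\langle #1\rangle}

\begin{document}
\title{The Boltzmann equation in Lipschitz domains with general wall laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A wall may reflect a rarefied gas, thermalise it, or do something in between,
and it may have edges and corners. We study the hard-sphere Boltzmann equation
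in an arbitrary bounded Lipschitz domain in $\R^3$. The wall law is any
measurable mixture of specular reflection with diffuse or nondegenerate
Cercignani--Lampis scattering. We prove local well-posedness for large,
possibly unbounded data in polynomially weighted $L^p$ spaces, $p>18$.
Data that are bounded in such a space and $L^1$-close to the Maxwellian,
with the same conserved quantities, give global solutions that converge to it
exponentially fast. The proof combines a Korn-type inequality containing a
wall term with an averaging lemma that holds up to a Lipschitz boundary.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A gas in a container obeys two collision laws, one between molecules and one
at the wall. The second is far from canonical. A molecule may be reflected
like a billiard ball, may be re-emitted at the wall temperature, or may
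remember part of its velocity, as in the Cercignani--Lampis model \cite{CL}.
Moreover, containers are often polyhedral, and different faces may carry
different coatings.

In all these situations one expects that a gas near equilibrium exists for all
times and relaxes exponentially. The known proofs depend strongly on the wall
law, and they require a smooth or very special boundary. We give one proof
that covers all bounded Lipschitz domains and a large class of wall laws.

\subsection{Impermeability and Korn's inequality}
No mass crosses the wall, so the bulk velocity has zero normal trace. Since
\cite{DV} it is known that this condition enters the trend to equilibrium
through Korn's inequality. The constructive estimates in \cite{BCMT,CK} build
it into auxiliary elliptic problems. They then need $H^2$ regularity, which
fails in Lipschitz domains.

Our starting point is an idea of Gazca-Orozco, Gmeineder, Maringov\'a
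Kokavcov\'a and Tscherpel \cite[Thm.~3.1]{GGMT}, developed for Nitsche's
method for fluids with slip. They keep the boundary condition out of the
function space. An interior Korn inequality controls a field up to rigid
motions, and a boundary term only has to be a norm on this finite dimensional
space. We apply this argument to local Maxwellians in space-time. The boundary
term now measures the failure of the wall law, and neither elliptic regularity
nor a smooth normal is needed.

\subsection{Models and key difficulties}
Linear decay does not by itself give a nonlinear theorem. There are three
further obstacles.
\medskip

\textbf{Rough boundaries.} The $L^2$--$L^\infty$ method of Guo \cite{Guo}
needs control of the reflected trajectories issuing from \emph{every} point;
see \cite{KKL} for the difficulties, even in analytic domains. We do not seek
an $L^\infty$ bound. Instead, a Rellich-type multiplier bounds the traces, and
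this yields a small gain of integrability for velocity averages up to the
boundary. Only single free flights are used.
\medskip

\textbf{The quadratic collision term.} In $L^p$ a quadratic term appears to
halve the exponent, which a small gain cannot repair. However, the gain term
can be measured against the true collision frequency. In the $L^p$ energy
estimate this leaves a velocity average to the power $p+2$, whereas averaging
controls the power $9p/8$. The estimate therefore closes for large $p$.
\medskip

\textbf{Tails and thermal walls.} This argument needs polynomial velocity
weights, while thermal walls are contractions for Gaussian weights. We
construct weights adapted to both.

\subsection{Available results near equilibrium}
Guiraud \cite{Gui} considered thermalising walls in smooth convex domains. Guo
\cite{Guo} treated diffuse reflection in smooth domains and specular
reflection in analytic strictly convex ones. Analyticity was removed in
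\cite{KL1}, and certain analytic nonconvex cylinders and tori are covered by
\cite{KL2,KKL}. For Maxwell's law, \cite{BG} requires a large accommodation
coefficient, and \cite{GZ,Med} work near the hydrodynamic limit. Edges are
allowed in \cite{CD,Med}, in special geometries with a prescribed pattern of
reflection laws. For Cercignani--Lampis walls, \cite{Ch} proves local
well-posedness and studies steady states for coefficients near the diffuse
values. Renormalised solutions exist for large data \cite{Mis}, but come with
neither uniqueness nor a rate.

\subsection{Contributions of this work}
We prove existence, uniqueness and exponential stability in every bounded
Lipschitz domain, at every fixed Knudsen number, and without any lower bound
or regularity for the accommodation coefficient. To our knowledge, this was
open for general polyhedra. We also know of no such result for
Cercignani--Lampis walls with general coefficients in nonconvex domains,
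however smooth. The data may be unbounded and may contain vacuum.

Several ingredients besides \cite{GGMT} have precedents. Space-time divergence
and Lions-type inequalities are used for hypocoercivity in \cite{AAMN,DHHM}.
Velocity averaging goes back to \cite{GLPS}, and its use on square roots is in
the spirit of \cite{AS}. The collision estimates build on Carleman's
representation \cite{Car} and the homogeneous $L^p$ theory \cite{MV}. Modified
weights at the wall appear in \cite{Mis,CM}. The passage to polynomial tails
follows \cite{Caf,GMM}, and data of large amplitude were considered in
\cite{DHWY}.

We do not prove that the solutions are bounded. The wall is isothermal, the
exponents are not optimised, and one borderline family of Cercignani--Lampis
parameters is excluded; see Example~\ref{ex:CL}.

\subsection{Outline}
Section~\ref{sec:model} describes the model and summarises the result.
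Section~\ref{sec:korn} contains the Korn-type inequality, and
Section~\ref{sec:tools} the estimates for transport and collisions. The main
result, Theorem~\ref{thm:main}, is stated and proved in
Section~\ref{sec:main}. The weights are constructed in Appendix~\ref{app}.

\section{Model and main results}\label{sec:model}

Let $\Omega\subset\R^3$ be a bounded connected Lipschitz domain with outer
normal $n$, and let $\cO=\Omega\times\R^3$. With
$\T=\partial_t+v\cdot\nabla_x$ we consider
\begin{equation}\label{eq:B}
\T F=Q(F,F),\qquad F(0)=F_0\ge0 .
\end{equation}
Here $Q(F,G)=Q^+(F,G)-\nu[F]G$ is the hard-sphere operator in Carleman's form:
\[
Q^+(F,G)(v)=\int F(u)G(w)\,d\sigma_v(u,w),\qquad
\nu[F](v)=2\pi\int|v-u|F(u)\,du,
\]
where $d\sigma_v=2\delta_0((u-v)\cdot(w-v))\,du\,dw$. Thus $w$ is integrated
over the plane $v+(u-v)^\perp$ with density $2/|u-v|$. The measure $\sigma_v$
is symmetric in $(u,w)$, and on its support
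$|u-w|^2=|u-v|^2+|w-v|^2$ and $|v|^2\le|u|^2+|w|^2$. We write
$\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

\subsection{General wall laws and assumptions}
Let $\Gamma_\pm=\{(x,v)\in\partial\Omega\times\R^3:\pm v\cdot n>0\}$ and
$d\gamma=|v\cdot n|\,dS\,dv$. The boundary condition is
\begin{equation}\label{eq:wall}
F|_{\Gamma_-}=R(F|_{\Gamma_+}).
\end{equation}
To define $R$, fix $x$. We view a function on either half-space
$\{\pm v\cdot n>0\}$ as a function of
$\xi=(\xi_\tau,\xi_n)\in n^\perp\times\R^2\cong\R^4$, by setting
$v_\tau=\xi_\tau$ and $|v\cdot n|=|\xi_n|$. Then $|\xi|=|v|$, and $d\xi$
corresponds to $2\pi|v\cdot n|\,dv$. Specular reflection $R_s$ is the identity
in these variables. For $D=\operatorname{diag}(d_\tau,d_\tau,d_n,d_n)$ with
$|d_\tau|<1$ and $0\le d_n<1$, let $\mathcal G(\xi,\cdot)$ be the Gaussian
density with mean $D\xi$ and covariance $I-D^2$, and put
\[
R_D\varphi(\xi')=\int_{\R^4}\mathcal G(\xi,\xi')\varphi(\xi)\,d\xi .
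\]

\begin{assumption}[wall law]\label{as}
We have $R=(1-\alpha)R_s+\alpha R_D$, where
$\alpha\colon\partial\Omega\to[0,1]$ is measurable and $D$ is either zero or
invertible.
\end{assumption}

The operator $R$ is positive, preserves the mass flux at each $x$, and
satisfies $R\mu=\mu$. Hence it is a contraction for the norms of
$L^1(d\gamma)$ and $L^2(\mu^{-1}d\gamma)$.

The conserved quantities form a finite dimensional space $\cN$. If $\alpha=0$
a.e., then $\cN$ consists of the functions $a+\rho(x)\cdot v+e|v|^2$, where
$a,e\in\R$ and $\rho$ is an infinitesimal rigid motion with $\rho\cdot n=0$
a.e.\ on $\partial\Omega$. Otherwise $\cN$ consists of the constants.

\subsection{Statement of the main result}
The following is an informal version of Theorem~\ref{thm:main}.

\begin{quote}
\textbf{Metatheorem.} \emph{Let $p>18$ and let $k$ be large. Under
Assumption~\ref{as}, problem \eqref{eq:B}--\eqref{eq:wall} has a unique local
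solution whenever $(1+|v|)^kF_0\in L^p(\cO)$. If $F_0$ has the same conserved
quantities as $\mu$, and is close to $\mu$ in $L^1$ in terms of this $L^p$
norm, then the solution is global and tends to $\mu$ exponentially fast.}
\end{quote}

\subsection{Examples of boundary conditions}
\begin{example}[Maxwell's law]
For $D=0$ the operator $R_D$ is diffuse reflection. Thus specular, diffuse and
Maxwell walls are covered. So is a nonconvex polyhedron that reflects
diffusely on an arbitrary measurable set and specularly elsewhere.
\end{example}

\begin{example}[Cercignani--Lampis law]\label{ex:CL}
For $d_\tau=1-r_\tau$ and $d_n=\sqrt{1-r_n}$, the operator $R_D$ is the
Cercignani--Lampis kernel with accommodation coefficients $r_\tau\in(0,2)$ and
$r_n\in(0,1]$. Assumption~\ref{as} excludes only the case in which exactly one
of them equals $1$.
\end{example}

\section*{General notation}
We write $\jp v=(1+|v|^2)^{1/2}$. The space $L^r_k$ has the norm
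$\|f\|_{r,k}=\|\jp v^kf\|_{L^r(\cO)}$, and
$|f|_{r,k}=\|\jp v^kf\|_{L^r(\R^3)}$ is the corresponding norm in $v$ alone.
We set $H=L^2(\cO,\mu^{-1}dx\,dv)$ and $\nu=\nu[\mu]\simeq\jp v$. Constants in
$\lesssim$ may depend on $\Omega$, the wall law, the exponents and the chosen
weights.

\section{A Korn-type inequality with a wall term}\label{sec:korn}

Let $O=(0,1)\times\Omega$. For $z=(a,b,e)\colon O\to\R\times\R^3\times\R$ put
\[
z^\sharp=(a+b\cdot v+e|v|^2)\mu,\qquad
\mathbb Az=(\partial_ta,\ \partial_tb+\nabla a,\
\nabla^{\rm sym}b+\partial_te\,I,\ \nabla e).
\]
The components of $\mathbb Az$ are the coefficients of the cubic polynomial
$\mu^{-1}\T z^\sharp$ in $v$. The proof of the next result follows that of
\cite[Thm.~3.1]{GGMT}.

\begin{theorem}[Korn-type inequality]\label{thm:korn}
Let $[\,\cdot\,]$ be a continuous seminorm on $L^2(O)^5$, and let
$\mathcal K=\{z:\mathbb Az=0,\ [z]=0\}$. Then
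\[
\operatorname{dist}_{L^2(O)}(z,\mathcal K)\lesssim
\|\mathbb Az\|_{H^{-1}(O)}+[z]\qquad\text{for all }z\in L^2(O)^5 .
\]
\end{theorem}

\begin{proof}
Write $\equiv$ for equality modulo derivatives of $\mathbb Az$. We have
$\nabla e\equiv0$ and $\partial_ta\equiv0$. Second spatial derivatives of $b$
are combinations of first derivatives of $\nabla^{\rm sym}b$, so
$\nabla^2b\equiv0$. Also $\partial_t^2b\equiv-\nabla\partial_ta\equiv0$.
Hence $\nabla^3a\equiv-\partial_t\nabla^2b\equiv0$ and
$3\partial_t^3e\equiv-\partial_t^2\operatorname{div}b\equiv0$. Thus every third
derivative of $z$ is a combination of second derivatives of $\mathbb Az$.

By Ne\v cas' inequality \cite{Nec} on the Lipschitz domain $O$, there is a
polynomial $\pi$ of degree at most two with
\[
\|z-\pi\|_{L^2}\lesssim\|\nabla_{t,x}^3z\|_{H^{-3}}
\lesssim\|\mathbb Az\|_{H^{-1}} .
\]
On the finite dimensional space of such polynomials,
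$\|\mathbb A\pi\|_{H^{-1}}+[\pi]$ is a seminorm with null space $\mathcal K$.
Therefore
\[
\operatorname{dist}(\pi,\mathcal K)\lesssim\|\mathbb A\pi\|_{H^{-1}}+[\pi]
\lesssim\|\mathbb Az\|_{H^{-1}}+[z]+\|z-\pi\|_{L^2},
\]
and the claim follows.
\end{proof}

\begin{lemma}[the null space]\label{lem:null}
If $\mathbb Az=0$ and $z^\sharp$ satisfies \eqref{eq:wall}, then $z^\sharp$ is
independent of $t$ and belongs to $\cN\mu$.
\end{lemma}

\begin{proof}
By the previous proof $z$ is a polynomial, with $a=a(x)$ and $e=e(t)$. The
mass flux vanishes, so $b\cdot n=0$. Since $\operatorname{div}b=-3e'(t)$, the
divergence theorem gives $e'=0$, and so $\nabla^{\rm sym}b=0$. From
$\nabla a=-\partial_tb$ we get $\Delta a=0$ and $\nabla a\cdot n=0$. Hence $a$
is constant, and $b=\rho(x)$ is a tangential rigid motion. This settles the
case $\alpha=0$.

Otherwise $R_sz^\sharp=z^\sharp$ forces $R_Dz^\sharp=z^\sharp$ on
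$\{\alpha>0\}$. The operator $R_D$ multiplies the moments against $\xi_\tau$
and $|\xi_n|^2-2$ by $d_\tau$ and $d_n^2$, respectively. Thus $e=0$, and
$\rho$ vanishes on a set of positive area. The zero set of a nonzero rigid
motion lies in a line, so $\rho=0$.
\end{proof}

\section{Transport, averaging and collisions}\label{sec:tools}

\subsection{The transport problem}
Let $J=(t_0,t_1)$ be a bounded interval. By the area formula, almost every
line parallel to a given $v$ meets $\partial\Omega$ finitely often and
transversally. Consequently $J\times\cO$ is, up to a null set, a disjoint
union of maximal \emph{flights} $s\mapsto(t+s,x+sv,v)$. A flight starts on
$\{t_0\}\times\cO$ or $J\times\Gamma_-$, and ends on $\{t_1\}\times\cO$ or
$J\times\Gamma_+$. Lebesgue measure equals $ds\,d\pi$, where $d\pi$ is
$dx\,dv$ or $d\gamma\,dt$, taken at either end of the flight. Integration
along flights gives Green's formula
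\begin{equation}\label{eq:green}
\int_\cO\Theta(t_1)+\int_J\!\int_{\Gamma_+}\Theta\,d\gamma\,dt
=\int_\cO\Theta(t_0)+\int_J\!\int_{\Gamma_-}\Theta\,d\gamma\,dt
+\int_J\!\int_\cO\T\Theta .
\end{equation}

\begin{definition}\label{def:tr}
Let $g\in L^1(J\times\cO)$. We say that $f$ \emph{solves} $\T f=g$ if it is
absolutely continuous with derivative $g$ on almost every flight, its values
at both ends are $\pi$-integrable, and its boundary values satisfy
\eqref{eq:wall}.
\end{definition}

Such an $f$ belongs to $C(\overline J;L^1(\cO))$. Formula \eqref{eq:green} for
$|f|$ gives
\begin{equation}\label{eq:L1}
\|f(t)\|_{L^1}\le\|f(t_0)\|_{L^1}+\int_{t_0}^t\!\int_\cO g\operatorname{sgn}f .
\end{equation}
In particular, solutions of $\T f+\varsigma f=g$ with $\varsigma\ge0$ are
determined by $f(t_0)$. The following lemma is proved in Appendix~\ref{app}.

\begin{lemma}[weights]\label{lem:weights}
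There is $k_1=k_1(D)\ge14$ with the following property. For $k\ge k_1$,
$r\in[2,\infty)$ and $\delta\in(0,1]$ there are a weight
$m(x,v)\simeq\jp v^{kr}$ and constants $A,c>0$ such that
\begin{gather}
\tfrac14\jp v^{kr}\le m\le2\jp v^{kr}\quad\text{for }|v|\ge A,\qquad
|v\cdot\nabla_xm|\le\delta m,\label{eq:m1}\\
\int_{\Gamma_-}m|R\varphi|^r\,d\gamma
+c\int_{\Gamma_+}m|\varphi|^r\frac{v\cdot n}{\jp v^2}\,d\gamma
\le\int_{\Gamma_+}m|\varphi|^r\,d\gamma
\qquad\text{for all }\varphi.\label{eq:m2}
\end{gather}
\end{lemma}

\begin{lemma}[energy inequality]\label{lem:energy}
Let $m$ be as above and let $0\le\varsigma(v)\lesssim\jp v$. Assume that
$m|f_0|^r$ and $m|g|^r(1+\varsigma)^{1-r}$ are integrable. Then
$\T f+\varsigma f=g$, $f(t_0)=f_0$, has a unique solution. It is nonnegative
if $f_0,g\ge0$. For all $t\in\overline J$,
\begin{multline}\label{eq:energy}
\int_\cO m|f(t)|^r+r\int_{t_0}^t\!\int_\cO\varsigma m|f|^r
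+c\int_{t_0}^t\!\int_{\Gamma_+}m|f|^r\frac{v\cdot n}{\jp v^2}\,d\gamma\\
\le\int_\cO m|f_0|^r
+\int_{t_0}^t\!\int_\cO m\big(\delta|f|^r+r|f|^{r-2}fg\big),
\end{multline}
with all terms finite. The same holds for $r=2$, $m=\mu^{-1}$, $c=\delta=0$.
\end{lemma}

\begin{proof}
Let $f^{(0)}$ be obtained by integrating the equation along flights with zero
inflow. Let $f^{(j+1)}$ be obtained likewise with $f_0=g=0$ and inflow
$R(f^{(j)}|_{\Gamma_+})$. Integrate $\T(e^{-\delta t}m|f^{(j)}|^r)$ along
flights and use \eqref{eq:m2}, together with Young's inequality for $j=0$.
This shows that the outflow of $f^{(j)}$ is bounded in
$L^r(m\,d\gamma\,dt)$, and that the two interior norms on the left of
\eqref{eq:energy} are bounded, uniformly in $j$.

For $\vartheta<1$, the sum $f_\vartheta=\sum_j\vartheta^jf^{(j)}$ therefore
solves the problem with wall operator $\vartheta R$. By \eqref{eq:green} and
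\eqref{eq:m2} it satisfies \eqref{eq:energy}. The inequalities of Young and
Gronwall bound the left-hand side independently of $\vartheta$.

For the data $(|f_0|,|g|)$, these solutions increase as $\vartheta\uparrow1$.
Their limit has finite norms and dominates $f_\vartheta$. By dominated
convergence, $f_\vartheta\to f$ and \eqref{eq:energy} holds for $f$. By
H\"older's inequality, the boundary term in \eqref{eq:energy} controls the
norm of $f$ in $L^1(J\times\Gamma_+,d\gamma\,dt)$. So $f$ is a solution in the
sense of Definition~\ref{def:tr}.

Data for $m=\mu^{-1}$ are also admissible for a polynomial weight. Hence the
same series gives a solution, and the same argument gives the Gaussian
estimate.
\end{proof}

We denote by $S(t)$ the solution operator for $\varsigma=g=0$. It contracts
the $L^1$ norm by \eqref{eq:L1}.

\subsection{Velocity averages up to the boundary}
For given $r,k$ and $\Theta=\jp v^{kr}|f|^r$ we define
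\begin{align*}
U^{r,k}[f](t,x)&=\int_{\R^3}\Theta^{1/2}\jp v^{-8}\,dv,\\
\cM^{r,k}_J[f]&=\sup_{t\in\overline J}\int_\cO\Theta(t)
+\|\T\Theta\|_{L^1(J\times\cO)}
+\int_J\!\int_{\Gamma_+}\Theta\,\frac{v\cdot n}{\jp v^2}\,d\gamma\,dt .
\end{align*}

\begin{lemma}[averaging]\label{lem:av}
If $|J|\le1$ and $f$ is absolutely continuous on almost every flight, then
\[
\|U^{r,k}[f]\|_{L^{9/4}(J\times\Omega)}^2\le C(\Omega)\,\cM_J^{r,k}[f].
\]
\end{lemma}

\begin{proof}
Write $U$ and $\cM$ for short. Let $B\subset J\times\Omega$ have positive
measure, and put $\theta=|B|^{1/8}\lesssim1$. Let $x_+(x,v)$ be the first
boundary point on the ray from $x$ in the direction $v$, and let
$Z=\{(x,v):v\cdot n(x_+)<\theta\}$.

\emph{1.\ Step (grazing flights):} The map $y\mapsto\omega=(y-x)/|y-x|$ on
$\partial\Omega$ has Jacobian $|\omega\cdot n(y)|\,|y-x|^{-2}$. By the area
formula, the directions with $\omega\cdot n(x_+)<s$ have measure at most
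$sL(x)$, where
\[
L(x)=\int_{\partial\Omega}|x-y|^{-2}\,dS(y)
\lesssim1+|\log\operatorname{dist}(x,\partial\Omega)| .
\]
In particular $L\in L^{100}(\Omega)$. Polar coordinates in $v$ give
$\int\mathbf 1_Z\jp v^{-16}dv\lesssim\theta L(x)$. Thus, by the
Cauchy--Schwarz inequality,
\[
\int_B\int\mathbf 1_Z\,\Theta^{1/2}\jp v^{-8}
\lesssim\cM^{1/2}\big(\theta|B|^{0.99}\big)^{1/2}.
\]

\emph{2.\ Step (the remaining flights):} These end either at time $t_1$ or on
$\Gamma_+$ with $v\cdot n\ge\theta$. Let $\Theta^*$ be the supremum of
$\Theta$ on a flight. It is at most the final value plus $\int|\T\Theta|\,ds$.
Over the flights in question we therefore have
$\int\Theta^*\jp v^{-2}d\pi\lesssim\cM/\theta$. If $\tau_B$ is the time that a
flight spends in $B$, then
\[
\int_B\int(1-\mathbf 1_Z)\Theta^{1/2}\jp v^{-8}
\lesssim(\cM/\theta)^{1/2}\Big(\int\tau_B^2\jp v^{-3}\,d\pi\Big)^{1/2}.
\]
Substituting $(t',x')=(t+s,x+sv)$, we bound the last integral by
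\[
\int_B\int_{\R\times\R^3}\mathbf 1_B(t+s,x+sv)\jp v^{-3}\,ds\,dv\,dx\,dt
=\int_B\!\int_B\frac{dx'\,dt'\,dx\,dt}{(|t-t'|^2+|x-x'|^2)^{3/2}}
\lesssim|B|^{5/4}.
\]

Together, the two steps give $\int_BU\lesssim\cM^{1/2}|B|^{0.5575}$. Since
$0.5575>5/9$, this is a weak $L^q$ bound for some $q>9/4$, which implies the
claim.
\end{proof}

\subsection{Collision estimates}
For $N\in(0,\infty]$, a subscript $N$ indicates that only collisions with
relative speed at most $N$ are kept. This means $|u-w|\le N$ in $Q^+_N$ and
$|v-u|\le N$ in $\nu_N$.

\begin{lemma}\label{lem:radon}
We have $|Q^+(F,G)|_{2,0}\lesssim|F|_{2,3/2}|G|_{1,0}$. For $\ell\ge0$,
\begin{equation}\label{eq:bil}
\big|Q^+(|F|,|G|)+\nu[|F|]\,|G|\big|_{2,\ell}
\lesssim|F|_{1,1}|G|_{2,\ell+2}+|G|_{1,1}|F|_{2,\ell+2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $w$ and write $v=w+s\omega$. The integral of $\jp u^{-3}$ over any plane
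is at most $2\pi$. Hence, by the Cauchy--Schwarz inequality on each plane,
\[
\int\frac{dv}{|v-w|^2}\Big(\int_{v+(v-w)^\perp}F\Big)^2
=\int_{\mathbb S^2}\!\int_0^\infty
\Big(\int_{u\cdot\omega=w\cdot\omega+s}F\Big)^2ds\,d\omega
\lesssim|F|_{2,3/2}^2 .
\]
Minkowski's inequality in $w$ gives the first claim. The second follows from
$\jp v^\ell\lesssim\jp u^\ell+\jp w^\ell$ and
$\nu[|F|]\lesssim\jp v|F|_{1,1}$.
\end{proof}

From now on $k_0=\max\{k_1,1200\}$.

\begin{lemma}[absorption by the collision frequency]\label{lem:coll}
Let $k\ge k_0$, let $m$ be as in Lemma~\ref{lem:weights}, and let $F\ge0$. The
following estimates hold for each $x$, with integrals taken in $v$.

\emph{(a)} If $r=2$, then
\begin{multline*}
\int m|\varphi|\big(2Q^+(F,|f|)+\nu[|f|]F\big)
\le\frac14\Big(\int m\nu[F]\varphi^2\Big)^{1/2}
\Big(\int m\nu[F]f^2\Big)^{1/2}\\
+C|f|_{1,1}|F|_{2,k+2}|\varphi|_{2,k}.
\end{multline*}

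\emph{(b)} If $r=p\ge4$ and $U=U^{p,k}[F]$, then, uniformly in $N$,
\[
\int mF^{p-1}Q_N^+(F,F)\le\frac12\int m\nu_N[F]F^p
+\frac\delta p\int mF^p+CU^{2+4/p}.
\]
\end{lemma}

\begin{proof}
\emph{1.\ Step (one slow particle):} Put $\Lambda=k+A+1$, and let
$Q_N^\sharp(F,G)$ be the part of $Q_N^+(F,G)$ on which
$|v-u|\ge\Lambda\jp u$. There we have $|v|,|w|\ge A$ and
\[
\jp v\le(1+\Lambda^{-1})|v-u|,\qquad\jp w\ge(1-\Lambda^{-1})|w-u| .
\]
Hence $\jp v^k\le9\chi^k\jp w^k$ with $\chi=|v-u|/|w-u|$.

For fixed $v,u$ we integrate over the plane and use $|v-u|\le|w-u|$. For fixed
$u,w$ the point $v$ ranges over a sphere, on which $\chi^2$ is uniformly
distributed in $[0,1]$. These two computations give
\begin{align*}
\int_{|u-w|\le N}\chi^kF(u)\,d\sigma_v&\le\frac2{k-2}\,\nu_N[F](v),\\
\int\!\!\int_{|u-w|\le N}\chi^kF(u)\phi(w)\,d\sigma_v\,dv
&=\frac2{k+2}\int\nu_N[F]\phi .
\end{align*}
H\"older's inequality for the measure $\chi^kF(u)\,d\sigma_v\,dv$ and
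\eqref{eq:m1} now yield
\begin{equation}\label{eq:sharp}
\int m|\varphi|^{r-1}Q^\sharp_N(F,|G|)\le\frac{144}{k-2}
\Big(\int m\nu_N[F]|\varphi|^r\Big)^{1-1/r}
\Big(\int m\nu_N[F]|G|^r\Big)^{1/r}.
\end{equation}
The constant is at most $1/8$.

\emph{2.\ Step (proof of (a)):} On the remaining collisions
$\jp v\lesssim\jp u$. Their contribution to $\jp v^kQ^+(F,|f|)$ is thus
bounded by $CQ^+(\jp\cdot^kF,|f|)$. Apply Lemma~\ref{lem:radon} and
$\nu[|f|]\lesssim\jp v|f|_{1,1}$.

\emph{3.\ Step (proof of (b)):} By symmetry,
$Q^+_N(F,F)\le2Q^\sharp_N(F,F)+2Q^\flat$. Here $Q^\flat$ is the integral over
the set
\[
E_v=\{|v-w|\le|v-u|\le N,\ \ |v-u|<\Lambda\jp u,\ \ |v-w|<\Lambda\jp w\}.
\]
For fixed $u$, the variable $w$ lies in a disc of radius $|v-u|$. Hence
$\int_{E_v}F(u)\,d\sigma_v\le\nu_N[F](v)$, and H\"older's inequality gives
\[
\jp v^kQ^\flat\le\nu_N[F]^{1-2/p}I^{2/p},\qquad
I(v)=\int_{E_v}F(u)\big(\jp v^kF(w)\big)^{p/2}d\sigma_v .
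\]
Let $h=\jp v^kF$. On $E_v$ we have $\jp v\lesssim\jp w$ and
$\jp v\lesssim\jp u$, so
$(\jp v/\jp w)^{kp/2}\lesssim\jp u^8\jp w^{-8}$. Therefore
$I\lesssim Q^+(\jp\cdot^8F,\jp\cdot^{-8}h^{p/2})$. By Lemma~\ref{lem:radon}
and H\"older's inequality,
\[
\int I^2\lesssim|F|_{2,10}^2\,U^2
\le U^2\int h^2\jp v^{-8}\lesssim U^{2+4/p}.
\]
Finally,
\[
\int mF^{p-1}Q^\flat\lesssim
\Big(\int(1+\nu_N[F])h^p\Big)^{1-1/p}\Big(\int I^2\Big)^{1/p}.
\]
Young's inequality and \eqref{eq:sharp} complete the proof.
\end{proof}

\section{Well-posedness and stability}\label{sec:main}

Throughout this section $p\in(18,\infty)$, $k\ge k_0+5$ and $\ell=k-5$. We
shall use $|F|_{2,\ell+3}\lesssim|F|_{p,k}$. By \eqref{eq:bil} it implies
$Q(F,F)\in L^2_\ell$ for $F\in L^p_k$.

\begin{definition}[solution]
A \emph{solution} of \eqref{eq:B}--\eqref{eq:wall} on $[0,T]$ is a nonnegative
$F\in L^\infty(0,T;L^p_k)$ with $F(0)=F_0$ that solves $\T F=Q(F,F)$ in the
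sense of Definition~\ref{def:tr}.
\end{definition}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, and let
Assumption~\ref{as} hold.

\emph{(a)} For every $0\le F_0\in L^p_k$ there is $T_{\max}\in(0,\infty]$ such
that a unique solution exists on $[0,T]$ for each $T<T_{\max}$. If
$T_{\max}<\infty$, then $\|F(t)\|_{p,k}\to\infty$ as $t\uparrow T_{\max}$.

\emph{(b)} There are $\lambda,C_0>0$, and for all $M,\delta>0$ there are
$\varepsilon,C>0$, with the following property. If
\[
\|F_0\|_{p,k}\le M,\qquad\|F_0-\mu\|_{L^1(\cO)}\le\varepsilon,\qquad
\int_\cO(F_0-\mu)\psi=0\quad\text{for all }\psi\in\cN,
\]
then $T_{\max}=\infty$, and for all $t\ge0$
\[
\|F(t)-\mu\|_{2,\ell}\le C_0e^{-\lambda t}\|F_0-\mu\|_{2,\ell},\qquad
\|F(t)\|_{p,k}\le Ce^{\delta t}.
\]
\end{theorem}

By interpolation, $F(t)-\mu$ also decays exponentially in $L^q_\ell$ for any
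prescribed $q\in[2,p)$, once $\delta$ is chosen small.

\subsection{Approximation and a priori estimates}
Let $\theta_N(F)=(1+|F|_{p,k}/N)^{-1}$. This factor does not depend on $v$. We
consider
\begin{equation}\label{eq:approx}
\T F_N=\theta_N(F_N)\,Q_N(F_N,F_N),\qquad F_N(0)=F_0 .
\end{equation}

\begin{lemma}[approximate solutions]
Problem \eqref{eq:approx} has a nonnegative solution in
$L^\infty(0,1;L^p_k)$, and its right-hand side belongs to the same space.
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality for $\sigma_v$,
\[
|Q_N^+(F,G)(v)|^2\le C_N\int_{|u-v|\le N}\frac{F(u)^2}{|u-v|}\,du
\int_{|w-v|\le N}\frac{G(w)^2}{|w-v|}\,dw .
\]
Since $p>3$, it follows that $|Q_N(F,G)|_{p,k}\le C_N|F|_{p,k}|G|_{p,k}$. So
the right-hand side of \eqref{eq:approx} is globally Lipschitz in $L^p_k$.
Moreover $\theta_N(F)\nu_N[F]$ is bounded by a constant $\varsigma$. Add
$\varsigma F_N$ to both sides and iterate, using Lemma~\ref{lem:energy}. The
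iteration preserves nonnegativity and is a contraction on time intervals of a
fixed length.
\end{proof}

\begin{lemma}[a priori estimates]\label{lem:apriori}
Let $X_0=1+\|F_0\|_{p,k}$ and $U_N=U^{p,k}[F_N]$. There are $c>0$ and
$b_0=b_0(p)$ such that, with $\tau=cX_0^{-b_0}\le1$ and uniformly in $N$,
\begin{equation}\label{eq:ap1}
\sup_{t\le\tau}\|F_N(t)\|_{p,k}^p
+\|U_N\|^2_{L^{9/4}((0,\tau)\times\Omega)}\lesssim X_0^p .
\end{equation}
If $m$ is the weight for $(p,k,\delta)$, then for $t\le\tau$
\begin{equation}\label{eq:ap2}
\int_\cO mF_N(t)^p\le e^{2\delta t}\Big(\int_\cO mF_0^p
+C_\delta\int_0^t\!\int_\Omega U_N^{2+4/p}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We apply \eqref{eq:energy} with $\varsigma=0$, and Lemma~\ref{lem:coll}(b).
With $E(t)=\int mF_N(t)^p$ this gives
\begin{multline*}
E(t)+\frac p2\int_0^t\!\int_\cO\theta_Nm\nu_N[F_N]F_N^p
+c\int_0^t\!\int_{\Gamma_+}mF_N^p\frac{v\cdot n}{\jp v^2}\,d\gamma\\
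\le E(0)+2\delta\int_0^tE+C_\delta\int_0^t\!\int_\Omega U_N^{2+4/p}.
\end{multline*}
Gronwall's inequality yields \eqref{eq:ap2}.

Now take $\delta=1$. By Lemma~\ref{lem:coll}(b) again, the terms in this
inequality also control $\|\T(\jp v^{kp}F_N^p)\|_{L^1}$. Hence
\[
\cM^{p,k}_{(0,t)}[F_N]\lesssim X_0^p+\int_0^t\!\int_\Omega U_N^{2+4/p},
\qquad t\le1 .
\]
The left-hand side is finite for fixed $N$, by Lemma~\ref{lem:energy}. Thus
$\zeta(t)=\|U_N\|^2_{L^{9/4}((0,t)\times\Omega)}$ is finite by
Lemma~\ref{lem:av}. It is continuous, with $\zeta(0)=0$. Lemma~\ref{lem:av}
and H\"older's inequality give
\[
\zeta(t)\lesssim\cM^{p,k}_{(0,t)}[F_N]\lesssim X_0^p+t^\beta\zeta(t)^{1+2/p},
\qquad\beta=1-\tfrac49\big(2+\tfrac4p\big)>0 .
\]
A continuity argument proves \eqref{eq:ap1} with $b_0=2/\beta$.
\end{proof}

\subsection{Convergence and uniqueness}

\begin{lemma}[difference estimate]\label{lem:diff}
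Let $J=(t_0,t_1)$ with $|J|\le1$. Let $F_1,F_2\in L^\infty(J;L^p_k)$ be
nonnegative solutions of $\T F_i=Q(F_i,F_i)+g_i$, where
$g_i\in L^2(J;L^2_\ell)$. Put $f=F_1-F_2$, $\bar F=(F_1+F_2)/2$ and
$Y(t)=\|f(t)\|_{2,\ell}$. Then
\begin{multline*}
\big\||f|_{1,1}\big\|^2_{L^{9/4}(J\times\Omega)}+\cM^{2,\ell}_J[f]\\
\lesssim Y(t_0)^2
+\Big(1+\big\||\bar F|_{2,\ell+2}\big\|^2_{L^{18}(J\times\Omega)}\Big)\int_JY^2
+\|g_1-g_2\|^2_{L^2(J;L^2_\ell)} .
\end{multline*}
\end{lemma}

\begin{proof}
We have
\[
\T f=2Q^+(\bar F,f)-\nu[\bar F]f-\nu[f]\bar F+g_1-g_2\in L^2(J;L^2_\ell).
\]
By uniqueness, Lemma~\ref{lem:energy} applies with exponents $(2,\ell)$ and
$\varsigma=0$. In particular $\cM=\cM_J^{2,\ell}[f]$ is finite.

We use Lemma~\ref{lem:coll}(a) twice: first in \eqref{eq:energy}, to keep the
term $\int m\nu[\bar F]f^2$ on the left, and then to bound
$\T(\jp v^{2\ell}f^2)$ in $L^1$. Since
$\frac49+\frac1{18}+\frac12=1$, we obtain
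\[
\cM\lesssim Y(t_0)^2+\|Y\|_{L^2}^2
+\Big(\big\||f|_{1,1}\big\|_{L^{9/4}}\big\||\bar F|_{2,\ell+2}\big\|_{L^{18}}
+\|g_1-g_2\|_{L^2(J;L^2_\ell)}\Big)\|Y\|_{L^2}.
\]
As $|f|_{1,1}\le U^{2,\ell}[f]$, Lemma~\ref{lem:av} bounds the $L^{9/4}$ norm
by $C\cM^{1/2}$. Young's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Uniqueness follows from Lemma~\ref{lem:diff} and Gronwall's inequality.

For existence, write \eqref{eq:approx} as $\T F_N=Q(F_N,F_N)+g_N$. On a
discarded collision with incoming velocities $u,w$ we have
$1\le2\jp u\jp w/N$. Also $1-\theta_N\le|F_N|_{p,k}/N$. Hence \eqref{eq:bil}
gives
\[
|g_N|_{2,\ell}\lesssim N^{-1}\big(|F_N|_{p,k}^2+|F_N|_{p,k}^3\big).
\]
By \eqref{eq:ap1}, $g_N\to0$ in $L^2(0,\tau;L^2_\ell)$. Lemma~\ref{lem:diff}
and Gronwall's inequality show that
$\cM^{2,\ell}_{(0,\tau)}[F_N-F_{N'}]\to0$ as $N,N'\to\infty$. So $F_N$
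converges to some $F\ge0$ in $L^2_\ell$, uniformly in time, and the boundary
values converge in $L^1(d\gamma\,dt)$. The collision terms converge in $L^1$,
because $\|Q(f,g)\|_{L^1}\lesssim\|f\|_{2,\ell}\|g\|_{2,\ell}$. Thus $F$ is a
solution on $[0,\tau]$. Since $\tau$ depends only on $\|F_0\|_{p,k}$, we obtain
a maximal solution and the continuation criterion.
\end{proof}

We record two bounds for this solution. Let $U=U^{p,k}[F]$ and
$X(t)=1+\|F(t)\|_{p,k}$. By Vitali's theorem, $U_N\to U$ in $L^1$. By
\eqref{eq:ap1} the convergence also holds in $L^{2+4/p}$. So \eqref{eq:ap1}
and \eqref{eq:ap2} pass to the limit. By uniqueness we may restart the
construction at any time and concatenate the estimates. For $t<T_{\max}$, and
for intervals $J$ with $|J|\le1$ and $\overline J\subset[0,T_{\max})$, this
gives
\begin{align}
X(t)^p&\le C_\delta\,e^{2\delta t}
\Big(X(0)^p+\int_0^t\!\int_\Omega U^{2+4/p}\Big),\label{eq:X}\\
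\|U\|_{L^{9/4}(J\times\Omega)}&\lesssim\sup_JX^{b_1},
\qquad b_1=b_1(p).\label{eq:U}
\end{align}
For \eqref{eq:U}, split $J$ into at most $C\sup_JX^{b_0}$ intervals to which
\eqref{eq:ap1} applies.

\subsection{Decay for the linearised equation}
Let $Kf=2Q^+(\mu,f)-\nu[f]\mu$ and $\cL=K-\nu$. Let $P$ be the orthogonal
projection in $L^2(\R^3,\mu^{-1})$ onto the span of $\mu,v\mu,|v|^2\mu$. We
use the following classical facts \cite[Ch.~7]{CIP}: $K$ is bounded and
self-adjoint on this space, $\cL P=0$, and
$-(\cL f,f)\ge c\|f-Pf\|^2$ for some $c>0$. By Lemma~\ref{lem:energy} and
Picard iteration, $\T f=\cL f$ defines a semigroup $V(t)$ on $H$.

Let $\Pi$ be the orthogonal projection in $H$ onto $\cN\mu$. It is given by
moments, so it extends to a bounded map $L^2_\ell\to H$. Apply
\eqref{eq:green} to $\psi f$ with $\psi\in\cN$. We have $\T\psi=0$, the
function $\psi$ is a collision invariant, and the wall preserves its flux.
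The required moments of the boundary values are finite by
\eqref{eq:energy}. Hence $\Pi$ is conserved by $V(t)$ and by the nonlinear
equation.

\begin{proposition}[Gaussian weight]\label{prop:gauss}
There is $c>0$ such that $\|V(t)f_0\|_H\lesssim e^{-ct}\|f_0\|_H$ whenever
$\Pi f_0=0$.
\end{proposition}

\begin{proof}
Let $f(t)=V(t)f_0$ and $\mathcal D^2=\int_0^1\|f-Pf\|_H^2\,dt$. By
\eqref{eq:energy}, $\|f(t)\|_H$ is nonincreasing and
$\mathcal D^2\lesssim\|f(0)\|_H^2-\|f(1)\|_H^2$.

Write $Pf=z^\sharp$. Then $\T z^\sharp=(\cL-\T)(f-Pf)$. Test this identity
with products of a function in $C_c^\infty(O)$ and a cubic polynomial in $v$.
The Gram matrix of the cubic polynomials with respect to $\mu$ is invertible,
so $\|\mathbb Az\|_{H^{-1}(O)}\lesssim\mathcal D$.

For $\phi\in L^2(0,1;H)$ define the wall seminorm
\[
[\phi]=\iint_{0<s<t<1}\|\phi(t)-S(t-s)\phi(s)\|_{L^1(\cO)}\,ds\,dt
\lesssim\|\phi\|_{L^2(0,1;H)} .
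\]
By \eqref{eq:L1}, $[f]\le\int_0^1\|\cL f\|_{L^1}\lesssim\mathcal D$. Hence
$[z^\sharp]\lesssim\mathcal D$.

If $\mathbb A\pi=0$ and $[\pi^\sharp]=0$, then $\pi^\sharp$ is transported by
$S$ and so satisfies \eqref{eq:wall}. By Lemma~\ref{lem:null} it lies in
$\cN\mu$. Theorem~\ref{thm:korn}, applied to the seminorm $z\mapsto[z^\sharp]$,
now shows that the distance from $f$ to $\cN\mu$ in $L^2(0,1;H)$ is at most
$C\mathcal D$. Since $\Pi f(t)=0$, we conclude that
\[
\|f(1)\|_H^2\le\int_0^1\|f\|_H^2\,dt\lesssim\|f(0)\|_H^2-\|f(1)\|_H^2 .
\]
Iteration proves the claim.
\end{proof}

\begin{proposition}[polynomial weight]\label{prop:poly}
There are $\lambda>0$ and $C_L\ge1$ with the following property. Let
$f\in L^\infty(0,T;L^2_{\ell+1})$ solve $\T f=\cL f+g$, where
$g\in L^2(0,T;L^2_\ell)$ and $\Pi f(t)=0$ for all $t$. Then
\[
\|f(t)\|_{2,\ell}^2\le C_L^2\Big(e^{-4\lambda t}\|f(0)\|_{2,\ell}^2
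+\int_0^te^{-4\lambda(t-s)}\|g(s)\|_{2,\ell}^2\,ds\Big).
\]
\end{proposition}

\begin{proof}
Let $m$ be the weight for the exponents $(2,\ell)$ and
$\delta=\min\{1,\frac14\inf\nu\}$. Put $K_>=\mathbf 1_{|v|>\varrho}K$ and
$K_<=K-K_>$. Apply Lemma~\ref{lem:coll}(a) with $F=\mu$ and
$\varphi=\mathbf 1_{|v|>\varrho}\phi$. For large $\varrho$ we obtain
\[
\int m\phi K_>\phi\le\big(\tfrac14+C\varrho^{-1/2}\big)\int m\nu\phi^2
\le\tfrac12\int m\nu\phi^2 .
\]
The same lemma shows that $K\colon L^2(m\nu)\to L^2(m/\nu)$ is bounded. By
Lemma~\ref{lem:radon}, so is $K_<\colon L^2_\ell\to H$.

Let $f_2\in L^\infty(0,T;H)$ solve $\T f_2+\nu f_2=K_>f_2+K_<f$ with
$f_2(0)=0$. It exists because $K_>$ is bounded on $H$. Then $f_1=f-f_2$ and
$f_2$ satisfy
\[
\T f_1+\nu f_1=K_>f_1+g,\qquad\T f_2=\cL f_2+K_<f_1 .
\]
Inequality \eqref{eq:energy} with $\varsigma=\nu$, applied on all
subintervals, gives the asserted bound for $f_1$ with some positive rate.
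Moreover,
\[
(1-\Pi)f_2(t)=\int_0^tV(t-s)(1-\Pi)K_<f_1(s)\,ds,\qquad\Pi f_2=-\Pi f_1 .
\]
Proposition~\ref{prop:gauss} gives the bound for $f_2$, with a smaller rate.
\end{proof}

\subsection{Global existence and decay}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Let $f=F-\mu$ and $Y(t)=\|f(t)\|_{2,\ell}$. Then $\T f=\cL f+Q(f,f)$ and
$\Pi f=0$. On bounded subsets of $L^p_k$, convergence in $L^1$ implies
convergence in $L^2_\ell$; to see this, cut off large velocities and
interpolate. Hence $Y$ is continuous, and we may assume that $Y_0=Y(0)$ is
positive and as small as we wish in terms of $M$ and $\delta$. We may also
decrease $\delta$.

\emph{1.\ Step (interpolation):} Define $\vartheta\in(0,\frac19)$ by
$\frac1{18}=\frac\vartheta2+\frac{1-\vartheta}p$. Since
$k-5\vartheta\ge\ell+4$, H\"older's inequality gives
\begin{equation}\label{eq:i1}
\big\||f(t)|_{2,\ell+2}\big\|_{L^{18}(\Omega)}\lesssim\|f(t)\|_{18,\ell+4}
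\lesssim Y(t)^\vartheta X(t).
\end{equation}
Next, $U\le C+CU^{p,k}[f]$. With $\kappa=\frac p{2(p-2)}<\frac8{10}$,
H\"older's inequality gives
\[
\int_\Omega U^{p,k}[f]\,dx=\int_\cO\jp v^{kp/2-8}|f|^{p/2}
\lesssim Y^{2\kappa}X^{p(1-\kappa)} .
\]
We interpolate $(U-C)_+$ between this $L^1$ bound and \eqref{eq:U}. This
yields exponents $a,b>0$, depending only on $p$, and a constant $C_1$ such that
\begin{equation}\label{eq:i2}
\int_J\!\int_\Omega U^{2+4/p}\le C_1|J|+C\sup_JY^a\,\sup_JX^b
\qquad\text{if }|J|\le1 .
\end{equation}
We fix $\delta\le1$ with $b\delta<a\lambda$ and $\delta<\vartheta\lambda$.

\emph{2.\ Step (continuity argument):} Suppose that $T<T_{\max}$ and that for
all $t\le T$
\begin{equation}\label{eq:boot}
Y(t)\le2C_LY_0e^{-\lambda t},\qquad
\int_0^t\!\int_\Omega U^{2+4/p}\le C_1t+1 .
\end{equation}
Both inequalities are strict at $t=0$, and their left-hand sides are
continuous. We show that both remain strict on $[0,T]$.

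By \eqref{eq:X} we have $X(t)\le M_1e^{\delta t}$ on $[0,T]$, where $M_1$
depends on $M$ and $\delta$ but not on $T$ or $Y_0$. Fix $t\le T$ and let
$J_j=(j,j+1)\cap(0,t)$. Summing \eqref{eq:i2} over these intervals gives
\[
\int_0^t\!\int_\Omega U^{2+4/p}
\le C_1t+CY_0^aM_1^b\sum_{j\ge0}e^{-(a\lambda-b\delta)j}\le C_1t+\tfrac12
\]
if $Y_0$ is small.

By \eqref{eq:i1}, the quantity
$\varpi=\sup_{s\le T}\||f(s)|_{2,\ell+2}\|_{L^{18}(\Omega)}$ is at most
$CY_0^\vartheta M_1$. In particular we may assume $\varpi\le1$.
Lemma~\ref{lem:diff}, with $F_1=F$ and $F_2=\mu$, gives
$\||f|_{1,1}\|_{L^{9/4}(J_j\times\Omega)}\lesssim\sup_{J_j}Y$. Hence, by
\eqref{eq:bil} and $\frac49+\frac1{18}=\frac12$,
\[
\|Q(f,f)\|_{L^2(J_j;L^2_\ell)}\lesssim\varpi\sup_{J_j}Y
\lesssim\varpi Y_0e^{-\lambda j}.
\]
Proposition~\ref{prop:poly} now yields
\[
Y(t)^2\le C_L^2(1+C\varpi^2)Y_0^2e^{-2\lambda t}
\le2C_L^2Y_0^2e^{-2\lambda t}
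\]
if $Y_0$ is small.

Thus \eqref{eq:boot} holds on all of $[0,T_{\max})$, and
$X(t)\le M_1e^{\delta t}$ there. By part~(a), $T_{\max}=\infty$. This proves
the theorem with $C_0=2C_L$.
\end{proof}

\appendix
\section{Construction of the weights}\label{app}

We prove Lemma~\ref{lem:weights}. Since $\Omega$ is Lipschitz, a partition of
unity gives a smooth field $\iota$ with $|\iota|\le1$ and
$\iota\cdot n\le-c_0<0$ a.e.\ on $\partial\Omega$. Let $\phi_0$ be a smooth
cut-off function with values in $[0,1]$, equal to one on $B_{c_0/4}$ and
supported in $B_{c_0/2}$. Put
\[
\Phi_1=\phi_0(v-\iota(x)),\qquad\Phi_2=\frac{\iota(x)\cdot v}{\jp v^2},\qquad
W_0=\jp v^{-\kappa},\quad\kappa=\frac{kr}{r-1}>k .
\]
Note that $\Phi_1=0$ on $\Gamma_+$ and for $|v|\ge2$. With parameters
$\eta\in(0,1]$ and $0<\varepsilon'\le\varepsilon\le\frac14$ we define
\[
W=W_0+\mu/\eta,\qquad m=W^{1-r}(1-\varepsilon\Phi_1-\varepsilon'\Phi_2).
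\]
Since $|v\cdot\nabla_x\Phi_i|\lesssim1$, we can fix $\varepsilon$ such that
\eqref{eq:m1} holds for all $\varepsilon'$ and $\eta$, with $A$ depending on
$\eta$. By convexity it suffices to prove \eqref{eq:m2} at each boundary point
for $R_s$ and $R_D$ separately, with constants independent of the point.

\emph{1.\ Step (specular reflection):} If $v\cdot n>0$ and
$v'=v-2(v\cdot n)n$, then
\[
W(v')=W(v),\qquad\Phi_1(v')\ge0=\Phi_1(v),\qquad
\Phi_2(v')-\Phi_2(v)\ge2c_0\frac{v\cdot n}{\jp v^2}.
\]
This gives \eqref{eq:m2} for $R_s$, for any choice of the parameters.

\emph{2.\ Step (tails):} We claim that, for $k$ large in terms of $D$, the
function $R_DW_0$ is bounded and
\begin{equation}\label{eq:tail}
R_DW_0\le\tfrac12W_0\qquad\text{for }|\xi'|>A_0,
\end{equation}
with some $A_0\ge2$. Boundedness follows from
$\mathcal G\lesssim e^{-|\xi'-D\xi|^2/2}$ and $\kappa>4$. If $D=0$, then
$R_DW_0$ is a multiple of $\mu$, and \eqref{eq:tail} is clear.

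Otherwise let $d=\|D\|\in(0,1)$. Where $|\xi|<d^{-1/2}|\xi'|$ we have
$|\xi'-D\xi|\ge(1-\sqrt d)|\xi'|$, so this region contributes a Gaussian in
$\xi'$. On the complement we use $\int\mathcal G\,d\xi=1/\det D$. Hence
\[
\limsup_{|\xi'|\to\infty}\frac{R_DW_0}{W_0}\le\frac{d^{\kappa/2}}{\det D},
\]
which is at most $\frac14$ for $k\ge k_1(D)$. This proves \eqref{eq:tail}.

\emph{3.\ Step (thermal scattering):} By H\"older's inequality,
$|R_D\varphi|^r\le(R_DW)^{r-1}R_D(|\varphi|^rW^{1-r})$. Let $\mathbb E_\xi$ and
$\mathbb P_\xi$ refer to the law $\mathcal G(\xi,\cdot)$. With
$\Psi=(R_DW/W)^{r-1}(1-\varepsilon\Phi_1)$ we obtain
\begin{equation}\label{eq:psi}
\int|R_D\varphi|^rW^{1-r}(1-\varepsilon\Phi_1)\,d\xi'
\le\int|\varphi|^rW^{1-r}\,\mathbb E_\xi\Psi\,d\xi .
\end{equation}
Since $R_D\mu=\mu$,
\[
\frac{R_DW}W=1+\eta\,\frac{R_DW_0-W_0}{\mu+\eta W_0}.
\]
By \eqref{eq:tail}, there is $C_2$ independent of $\eta$ such that
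\[
\Psi\le1-\varepsilon\Phi_1+\eta\Xi,\qquad
\Xi=C_2\mathbf 1_{|\xi'|\le A_0}-\tfrac14W_0\mathbf 1_{|\xi'|>A_0}.
\]
Moreover, $\limsup_{|\xi'|\to\infty}\Psi\le\frac12$ for each fixed $\eta$.

The probability $\mathbb P_\xi(|\xi'|\le A_0)$ decays like a Gaussian in
$|D\xi|$. Hence there is $\varrho_0$, independent of $\eta$, such that
$\mathbb E_\xi\Xi\le-c\jp{D\xi}^{-\kappa}$ for $|D\xi|\ge\varrho_0$. For
$|D\xi|\le\varrho_0$ we have $\mathbb E_\xi\Phi_1\ge c_1>0$, uniformly in $x$.
We choose $\eta\le\varepsilon c_1/(2C_2)$. Then $\mathbb E_\xi\Psi$ is bounded
away from $1$ whenever $|D\xi|$ stays bounded, and its upper limit as
$|D\xi|\to\infty$ is at most $\frac12$. Thus
$\sup_{x,\xi}\mathbb E_\xi\Psi\le1-c_2$ for some $c_2>0$.

Finally, $m\le(1+\varepsilon')W^{1-r}(1-\varepsilon\Phi_1)$ on $\Gamma_-$ and
$m\ge(1-\varepsilon')W^{1-r}$ on $\Gamma_+$. For small $\varepsilon'$,
\eqref{eq:psi} therefore gives
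\[
\int m|R_D\varphi|^r\,d\xi'\le(1-\tfrac12c_2)\int m|\varphi|^r\,d\xi .
\]
This implies \eqref{eq:m2} for $R_D$ and completes the proof. \qed

\begin{thebibliography}{GGMT}
\bibitem[AAMN]{AAMN} D.~Albritton, S.~Armstrong, J.-C.~Mourrat, M.~Novack,
Variational methods for the kinetic Fokker--Planck equation,
Anal.\ PDE 17 (2024).
\bibitem[AS]{AS} D.~Ars\'enio, L.~Saint-Raymond, Compactness in kinetic
transport equations and hypoellipticity, J.~Funct.\ Anal.\ 261 (2011).
\bibitem[BCMT]{BCMT} A.~Bernou, K.~Carrapatoso, S.~Mischler, I.~Tristani,
Hypocoercivity for kinetic linear equations in bounded domains with general
Maxwell boundary condition, arXiv:2102.07709.
\bibitem[BG]{BG} M.~Briant, Y.~Guo, Asymptotic stability of the Boltzmann
equation with Maxwell boundary conditions, J.~Differential Equations 261 (2016).
\bibitem[Caf]{Caf} R.~Caflisch, The fluid dynamic limit of the nonlinear
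Boltzmann equation, Comm.\ Pure Appl.\ Math.\ 33 (1980).
\bibitem[Car]{Car} T.~Carleman, \emph{Probl\`emes math\'ematiques dans la
th\'eorie cin\'etique des gaz}, Almqvist \& Wiksell, 1957.
\bibitem[CM]{CM} K.~Carrapatoso, S.~Mischler, The Landau equation in a domain,
preprint, 2024.
\bibitem[CIP]{CIP} C.~Cercignani, R.~Illner, M.~Pulvirenti,
\emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.
\bibitem[CL]{CL} C.~Cercignani, M.~Lampis, Kinetic models for gas-surface
interactions, Transport Theory Statist.\ Phys.\ 1 (1971).
\bibitem[Ch]{Ch} H.~Chen, Cercignani--Lampis boundary in the Boltzmann theory,
Kinet.\ Relat.\ Models 13 (2020).
\bibitem[CD]{CD} H.~Chen, R.~Duan, Boltzmann equation with mixed boundary
condition, arXiv:2401.01058.
\bibitem[CK]{CK} H.~Chen, C.~Kim, Macroscopic estimate of the linear Boltzmann
and Landau equations with specular reflection boundary, arXiv:2307.11693.
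\bibitem[DV]{DV} L.~Desvillettes, C.~Villani, On a variant of Korn's inequality
arising in statistical mechanics, ESAIM Control Optim.\ Calc.\ Var.\ 8 (2002).
\bibitem[DHHM]{DHHM} H.~Dietert, F.~H\'erau, H.~Hutridurga, C.~Mouhot,
Quantitative geometric control in linear kinetic theory, arXiv:2209.09340.
\bibitem[DHWY]{DHWY} R.~Duan, F.~Huang, Y.~Wang, T.~Yang, Global
well-posedness of the Boltzmann equation with large amplitude initial data,
Arch.\ Ration.\ Mech.\ Anal.\ 225 (2017).
\bibitem[GGMT]{GGMT} P.~A.~Gazca-Orozco, F.~Gmeineder,
E.~Maringov\'a Kokavcov\'a, T.~Tscherpel, A Nitsche method for incompressible
fluids with general dynamic boundary conditions, arXiv:2502.09550.
\bibitem[GLPS]{GLPS} F.~Golse, P.-L.~Lions, B.~Perthame, R.~Sentis, Regularity
of the moments of the solution of a transport equation,
J.~Funct.\ Anal.\ 76 (1988).
\bibitem[GMM]{GMM} M.~P.~Gualdani, S.~Mischler, C.~Mouhot, Factorization of
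non-symmetric operators and exponential $H$-theorem,
M\'em.\ Soc.\ Math.\ Fr.\ 153 (2017).
\bibitem[Gui]{Gui} J.-P.~Guiraud, An $H$-theorem for a gas of rigid spheres in
a bounded domain, in \emph{Th\'eories cin\'etiques classiques et relativistes},
CNRS, 1975.
\bibitem[Guo]{Guo} Y.~Guo, Decay and continuity of the Boltzmann equation in
bounded domains, Arch.\ Ration.\ Mech.\ Anal.\ 197 (2010).
\bibitem[GZ]{GZ} Y.~Guo, F.~Zhou, Boltzmann diffusive limit with Maxwell
boundary condition, arXiv:1809.06763.
\bibitem[KL1]{KL1} C.~Kim, D.~Lee, The Boltzmann equation with specular
boundary condition in convex domains, Comm.\ Pure Appl.\ Math.\ 71 (2018).
\bibitem[KL2]{KL2} C.~Kim, D.~Lee, Decay of the Boltzmann equation with the
specular boundary condition in non-convex cylindrical domains,
Arch.\ Ration.\ Mech.\ Anal.\ 230 (2018).
\bibitem[KKL]{KKL} G.~Ko, C.~Kim, D.~Lee, Dynamical billiard and a long-time
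behavior of the Boltzmann equation in general 3D toroidal domains,
arXiv:2304.04530.
\bibitem[Med]{Med} R.~Medina Rodriguez, The Boltzmann equation on smooth and
cylindrical domains with Maxwell boundary conditions, arXiv:2510.13260.
\bibitem[Mis]{Mis} S.~Mischler, Kinetic equations with Maxwell boundary
conditions, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ 43 (2010).
\bibitem[MV]{MV} C.~Mouhot, C.~Villani, Regularity theory for the spatially
homogeneous Boltzmann equation with cut-off,
Arch.\ Ration.\ Mech.\ Anal.\ 173 (2004).
\bibitem[Ne]{Nec} J.~Ne\v cas, Sur les normes \'equivalentes dans
$W^{(k)}_p(\Omega)$ et sur la coercivit\'e des formes formellement positives,
Presses de l'Universit\'e de Montr\'eal, 1966.
\end{thebibliography}
\end{document}
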